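\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}{Convention}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\hh}{\mathbf h}
\newcommand{\yy}{\mathbf y}
\newcommand{\ee}{\mathbf e}
\newcommand{\MM}{\mathcal M}
\newcommand{\sA}{\mathsf A}
\newcommand{\sE}{\mathsf E}
\newcommand{\sL}{\mathsf L}
\newcommand{\sM}{\mathsf M}
\newcommand{\sP}{\mathsf P}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Intrinsic approximation in higher degree]{Intrinsic Diophantine approximation on hypersurfaces of higher degree: algebraic points and curves}
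\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a nonsingular hypersurface over $\Q$ of degree $d\geq3$ which has a rational point, and whose dimension $k$ is large in terms of $d$. We ask how well a \emph{prescribed} real point of $X$ can be approximated by rational points of $X$. For every algebraic point satisfying no further relation of bounded degree, and for almost every point of every sufficiently nondegenerate analytic curve in $X$, we prove that the intrinsic exponent lies between $1-C_d/k$ and $1-c_d/k$, where $C_d,c_d>0$ depend only on $d$. In fact, the rational points of height at most $T$ obey the Manin--Peyre asymptotic in all small balls of radius at least $T^{-1+C_d/k}$ around such a point. This range is optimal up to the value of $C_d$, and goes far below the scale $T^{-1/2}$ at which estimates valid for all points must stop. The homogeneous dynamics used for quadrics is replaced by the circle method, whose minor arcs are controlled by a Roth-type inequality for the polars of $X$.
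\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and motivation}

Two central theorems of Diophantine approximation say that certain special points of $\R^k$ behave like random ones. By the theorems of Roth and Schmidt \cite{Schmidt}, this holds for algebraic points outside rational hyperplanes. By Kleinbock and Margulis's solution of Sprind\v zuk's conjecture \cite{KM}, it holds for almost all points of a nondegenerate curve. In both cases the existence of good approximations comes for free from the pigeonhole principle.

In \emph{intrinsic} approximation, a subject going back to Lang \cite{Lang}, the point lies on a variety and the approximating rationals have to lie on it too. Then existence becomes the main difficulty. For quadric hypersurfaces it was settled by Fishman, Kleinbock, Merrill and Simmons \cite{FKMS}, who showed that every point is approximable with exponent $1$ and that this is optimal. Their proof uses the orthogonal group, which acts transitively on the quadric. A nonsingular hypersurface of degree at least three has only finitely many projective automorphisms, so that approach is not available for it.

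This paper treats nonsingular hypersurfaces of every degree and of large dimension. For algebraic points and for points on curves, we determine the difference between the intrinsic exponent and $1$ up to a factor depending only on the degree, and we count the approximations asymptotically. The subspace theorem, which is normally used to rule out good approximations, is used here mainly to produce them.

\begin{convention}
We write $A\lesssim B$ or $A=O(B)$ if $|A|\leq CB$ for some constant $C$, and $A\asymp B$ if $A\lesssim B\lesssim A$. Implied constants may depend on the hypersurface, on the point being approximated, and on fixed weight functions. The Euclidean norm is $|\cdot|$, the distance from $v$ to $\Z^n$ is $\|v\|$, and $\ee(t)=\exp(2\pi it)$.
\end{convention}

\begin{convention}
Throughout, $F\in\Z[x_1,\ldots,x_n]$ is a form of degree $d\geq3$ whose gradient does not vanish on $\C^n\smallsetminus\{0\}$, and $X\subset\PP^{n-1}$ is the hypersurface $F=0$. We put
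\[
k=\dim X=n-2,\qquad C_d=2^{d+4}d^4 .
\]
A point of projective space and a vector representing it are denoted by the same letter.
\end{convention}

\subsection{Terminology and basic problems}
The \emph{height} $H(x)$ of $x\in X(\Q)$ is the norm of a primitive integer vector representing $x$. We use the distance $\dist(x,y)=|x\wedge y|/(|x||y|)$.

\begin{definition}
The \emph{intrinsic exponent} $\omega_X(\xi)$ of $\xi\in X(\R)$ is the supremum of those $\tau$ for which $\dist(x,\xi)\leq H(x)^{-\tau}$ has infinitely many solutions $x\in X(\Q)$. The \emph{uniform exponent} $\widehat\omega_X(\xi)$ is the supremum of those $\tau$ such that, for all large $T$, some $x\in X(\Q)$ satisfies $H(x)\leq T$ and $0<\dist(x,\xi)\leq T^{-\tau}$. We also let
\[
N_X(\xi;T,\rho)=\#\{x\in X(\Q):H(x)\leq T,\ \dist(x,\xi)\leq\rho\}.
\]
\end{definition}

If $n>(d-1)2^d$ and $X(\Q)\neq\emptyset$, then $X$ has $\asymp T^{n-d}$ rational points of height at most $T$, and they equidistribute \cite{Birch,Peyre}. This suggests that $N_X(\xi;T,\rho)$ should be of order $T^{n-d}\rho^k$, and that the exponent of a typical point should be
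\begin{equation}\label{expected}
\frac{n-d}{k}=1-\frac{d-2}{k}.
\end{equation}
We consider the following problems.
\begin{itemize}
\item[1.] Estimate $\omega_X(\xi)$ when $\xi$ is algebraic.
\item[2.] Estimate $\omega_X(\xi)$ for almost every point of a given curve in $X(\R)$.
\item[3.] For such $\xi$, decide how fast $\rho$ may tend to zero in an asymptotic formula for $N_X(\xi;T,\rho)$.
\end{itemize}
These problems concern null sets, so they cannot be answered by averaging over $X(\R)$.

\subsection{Earlier work}
On homogeneous varieties much is known. Besides \cite{FKMS}, we mention the work of Ghosh, Gorodnik and Nevo \cite{GGN}, and that of Kleinbock and de Saxc\'e \cite{KS} on subsets of quadrics. De Saxc\'e \cite{Saxce} computed the exponents of algebraic points and of points on submanifolds in flag varieties. The closest analogue of our counting theorem is the work of Huang and de Saxc\'e \cite{HS} on the local distribution of rational points in flag varieties.

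For general varieties there are upper bounds on the exponent: see \cite{FKMS2} for almost all points, and McKinnon and Roth \cite{MR} for algebraic points. Our upper bound is obtained by the method of \cite{MR}. The main new contribution is the lower bound.

Existence of solutions near a prescribed ray has been studied mostly for diagonal forms, beginning with Wright's work on Waring's problem with almost proportional summands \cite{Wright1}; see \cite{RR} for a recent account. For almost equal summands of size $T$, Daemen \cite{Daemen} obtained an asymptotic formula in intervals of length $T^{1/2+\epsilon}$. An argument of Wright \cite{Wright2} shows that the exponent $1/2$ cannot be lowered there, however many variables are used. In our notation this is the scale $\rho=T^{-1/2}$. For $d\geq3$ we know of no earlier asymptotic formula below that scale around a specified point of $X$.

\section{Main results}

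All the statements below involve an integer $D=D(n,d)\geq d$. Part of each assertion is that $D$ can be chosen in terms of $n$ and $d$ alone.

\begin{theorem}[Roth and Sprind\v zuk-type theorem for hypersurfaces]\label{thmexponent}
Suppose that $k>C_d$ and $X(\Q)\neq\emptyset$. Then the inequalities
\begin{equation}\label{mainineq}
1-\frac{C_d}{k}\ \leq\ \widehat\omega_X(\xi)\ \leq\ \omega_X(\xi)\ \leq\ \Big(\frac{\mathrm e}{d}\Big)^{1/k}
\end{equation}
hold for
\begin{itemize}
\item[(i)] every algebraic point $\xi\in X(\R)$ such that each rational form of degree at most $D$ vanishing at $\xi$ is divisible by $F$;
\item[(ii)] almost every point $\xi$ of any connected analytic submanifold $\MM\subset X(\R)$, for instance a curve, such that each real form of degree at most $D$ vanishing on $\MM$ is divisible by $F$.
\end{itemize}
\end{theorem}

Here $\mathrm e=2.718\ldots<d$, so \eqref{mainineq} gives
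\[
0<\tfrac12(\log d-1)\ \leq\ k\big(1-\omega_X(\xi)\big)\ \leq\ C_d .
\]
In particular the exponent is strictly smaller than on a quadric, but tends to the value for quadrics as the dimension grows.

\begin{remark}
Such points and curves are easy to write down, and they are dense in $X(\R)$. After a rational change of variables, assume that $x_n^d$ occurs in $F$. If a form of degree at most $D$ is not divisible by $F$, its resultant with $F$ with respect to $x_n$ is a nonzero form of degree at most $dD$. Hence (i) applies to every real point of $X$ of the shape
\[
\big(1,\ a_12^{1/q_1},\ \ldots,\ a_k2^{1/q_k},\ \xi_n\big),
\]
where the $a_i$ are nonzero rationals and the $q_i>dD$ are distinct primes. Similarly, (ii) applies to every analytic arc in $X(\R)$ of the shape $(1,\,b_1+t,\,b_2+t^q,\ldots,b_k+t^{q^{k-1}},\,\xi_n(t))$, where $b_i\in\R$ and $q>dD$ is an integer.
\end{remark}

\begin{remark}
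Some hypothesis on $\xi$ is needed. Let $d$ be even, $F=x_1^d+\cdots+x_{n-1}^d-x_n^d$, and $\xi=(1,0,\ldots,0,1)$. Any other rational point near $\xi$ satisfies $x_2^d+\cdots+x_{n-1}^d=x_n^d-x_1^d\geq|x_n|^{d-1}$. Therefore $\omega_X(\xi)\leq1/d$ in every dimension.
\end{remark}

The two cases of Theorem \ref{thmexponent} are handled together by means of the following notions.

\begin{definition}\label{defrank}
For $\xi\in\R^n\smallsetminus\{0\}$, let $Z(\xi)\subset\C^n$ be the common zero set of the rational forms of degree at most $D$ which vanish at $\xi$. The \emph{rank} of $\xi$ is the dimension of the cone $Z(\xi)$.
\end{definition}

\begin{definition}\label{defschmidt}
We call $\xi$ a \emph{Schmidt point} if the following holds for every $N\times N$ matrix $L$ whose entries are rational forms of a common degree $b\geq1$, with $Nb\leq D$ and $\det L(\xi)\neq0$. Let $L_1,\ldots,L_N$ be the linear forms given by the rows of $L(\xi)$. Then for each $\epsilon>0$, all but finitely many of the solutions $\yy\in\Z^N\smallsetminus\{0\}$ of
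\[
|L_1(\yy)\cdots L_N(\yy)|\leq|\yy|^{-\epsilon}
\]
lie in a finite union of proper rational subspaces.
\end{definition}

Both notions are unaffected by rescaling $\xi$. The points in Theorem \ref{thmexponent} are Schmidt points of rank $k+1$ (Lemma \ref{lemschmidt}). So the lower bound in \eqref{mainineq} is a consequence of the next result, in which
\[
\mathfrak S(\nu)=\sum_{q\geq1}\ \sum_{a\in(\Z/q\Z)^\times}q^{-n}S_{a,q}\,\ee(-a\nu/q),\qquad S_{a,q}=\sum_{b\in(\Z/q\Z)^n}\ee\big(aF(b)/q\big),
\]
and $v_k$ is the volume of the unit ball of $\R^k$.

\begin{theorem}[Counting in small balls]\label{thmcount}
Let $\xi\in X(\R)$ be a Schmidt point of rank $r>C_d+1$, with $|\xi|=1$. If $T\to\infty$ and $\rho\to0$ in such a way that $\rho\geq T^{-1+C_d/(r-1)}$, then
\[
N_X(\xi;T,\rho)=\left(\frac{v_k\,\mathfrak S(0)}{(n-d)\,\zeta(n-d)\,|\nabla F(\xi)|}+o(1)\right)T^{n-d}\rho^k .
\]
The constant $\mathfrak S(0)$ is positive if $X(\Q)\neq\emptyset$.
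\end{theorem}

For $r=k+1$, the formula holds as soon as it predicts $T^{C_d}$ points, a threshold independent of the dimension. The range $\rho\geq T^{-1+C/k}$ is impossible for any $C<d-2$, since the main term could then tend to zero. Smaller ranks are also of interest: by Lemma \ref{lemschmidt}, the theorem applies at almost every point of a Zariski dense analytic curve in any subvariety of $X$ over $\Q$ of dimension greater than $C_d$.

Theorem \ref{thmcount} is deduced from an affine statement, in which $\xi$ need not lie on $X$.

\begin{theorem}[Birch's theorem in short boxes]\label{thmbox}
Let $\xi\in\R^n$ be a Schmidt point of rank $r>C_d$, and let $w:\R^n\to\R$ be smooth with compact support. There are $c,\delta>0$ such that for all large $T$, all $K$ with $T^{C_d/r}\leq K\leq cT$, and all $\nu\in\Z$,
\[
\sum_{\substack{x\in\Z^n\\F(x)=\nu}}w\Big(\frac{x-T\xi}{K}\Big)=\mathfrak S(\nu)\mathfrak J(\nu)+O\big(K^{n-1}T^{1-d-\delta}\big).
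\]
Here $\mathfrak J(\nu)$ is the integral of $w((x-T\xi)/K)/|\nabla F(x)|$ over $\{F=\nu\}$ with respect to surface measure.
\end{theorem}

For $F=x_1^d+\cdots+x_n^d$ one has $\mathfrak S(\nu)\gtrsim1$ \cite[Theorem 4.6]{Vaughan}. Also, $\mathfrak J(\nu)\gtrsim K^{n-1}T^{1-d}$ if $F(T\xi)=\nu$, $w\geq0$ and $w(0)>0$. Hence Wright's barrier disappears for suitable algebraic proportions:

\begin{corollary}
Let $n>C_d$, and let $\xi_1,\ldots,\xi_n$ be positive algebraic numbers with $\sum\xi_i^d=1$ at which no nonzero rational form of degree at most $D$ vanishes. Then every large integer $\nu$ is a sum $x_1^d+\cdots+x_n^d$ with positive integers $x_i$ satisfying $|x_i-\xi_i\nu^{1/d}|\leq\nu^{C_d/(dn)}$.
\end{corollary}

\begin{remark}
We expect the exponents in Theorem \ref{thmexponent} to equal \eqref{expected}, but we do not prove this. We have not tried to optimize $C_d$, and the integer $D$ given by the proof is very large. The implied constants are ineffective, because the subspace theorem is.
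\end{remark}

\noindent\textbf{The structure of the paper.}
Differencing the exponential sum attached to a short box around $T\xi$ produces linear phases. Their frequencies are real multiples of the \emph{polars} $\nabla\partial_{h_1}\cdots\partial_{h_s}F(\xi)$, and we must show that these multiples stay away from nonzero integer vectors. For fixed $h_i$ this is a question for Schmidt's theorem, but here the $h_i$ grow like a power of $T$. We therefore regard the integer vector and the $h_i$ together as one rational point approximating the graph of the polar map.

Section \ref{secprelim} chooses the directions of differencing so that no polar degenerates. Section \ref{secroth} proves the required Roth-type inequality, modulo a volume computation which is carried out in Section \ref{secvolume}. Section \ref{secbox} proves Theorem \ref{thmbox}, and Section \ref{seccount} proves Theorems \ref{thmcount} and \ref{thmexponent}.

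\section{Preliminaries on Schmidt points and polars}\label{secprelim}

\subsection{The subspace theorem}
We use the following result of Breuillard and de Saxc\'e \cite[Theorem 1 and the comment on Pl\"ucker closures following it]{BS}. Let $\phi$ be an analytic map from an open ball to $\mathrm{GL}_N(\R)$. Suppose that the linear span of the endomorphisms $\bigoplus_{j=1}^N\wedge^j\phi(x)$ is defined over $\Q$. Then for almost every $x$, the rows of $\phi(x)$ satisfy the conclusion of Definition \ref{defschmidt}.

\begin{lemma}\label{lemschmidt}
\textup{(i)} Every real algebraic point is a Schmidt point.

\textup{(ii)} Let $X'\subset\PP^{n-1}$ be a subvariety defined over $\Q$, and let $\MM\subset X'(\R)$ be a connected analytic manifold. Suppose that every real form of degree at most $D$ vanishing on $\MM$ vanishes on $X'$. Then almost every $\xi\in\MM$ is a Schmidt point, and $Z(\xi)$ contains the cone over $X'$.
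\end{lemma}

\begin{proof}
Part (i) is Schmidt's subspace theorem \cite{Schmidt}.

In (ii), a form which does not vanish identically on $\MM$ vanishes on a null subset of it. There are countably many rational forms, so the statement about $Z(\xi)$ follows. For the same reason it suffices to consider a single matrix $L$ as in Definition \ref{defschmidt}, restricted to a coordinate ball in the cone over $\MM$ on which $\det L\neq0$.

A linear functional evaluated on $\bigoplus_j\wedge^jL(x)$ is a sum of forms of the distinct degrees $jb\leq D$. It vanishes on the ball if and only if each of these forms vanishes on $\MM$, that is, on $X'$. This is a rational linear condition on the functional, so the quoted theorem applies.
\end{proof}

\subsection{Polars}
For $0\leq s\leq d-1$ and $\hh=(h_1,\ldots,h_s)\in(\C^n)^s$, let
\[
G_s(x;\hh)=\nabla\partial_{h_1}\cdots\partial_{h_s}F(x),\qquad\langle\hh\rangle=|h_1|\cdots|h_s|,
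\]
where $\partial_h$ is the derivative in the direction $h$. The coordinates of $G_s$ are forms of degree $d-1-s$ in $x$ and are linear in each $h_i$. For $s=0$ we have $G_0=\nabla F$ and $\langle\hh\rangle=1$.

\begin{lemma}\label{lempolar}
Let $Z\subset\C^n$ be an irreducible cone of dimension $r\geq1$, and let $\kappa=\lceil r/(4d)\rceil$. For each $0\leq s\leq d-1$ there are subspaces $V_1,\ldots,V_s\subset\C^n$ of dimension $\kappa$, defined over $\Q$, such that for all nonzero $h_i\in V_i$,
\begin{equation}\label{polar1}
\dim\{x\in Z:G_s(x;\hh)=0\}\leq r/2 .
\end{equation}
Consequently, if $s=d-1$, the constant vector $G_s(\cdot\,;\hh)$ is nonzero. If $s\leq d-2$, then for all $m\in\C^n\smallsetminus\{0\}$,
\begin{equation}\label{polar2}
\dim\{x\in Z:m\wedge G_s(x;\hh)=0\}\leq r/2+1 .
\end{equation}
\end{lemma}

\begin{proof}
Consider the cone $I=\{(x,\hh)\in Z\times(\C^n)^s:G_s(x;\hh)=0\}$. By Euler's identity, $G_s(x;x,\ldots,x)$ is a nonzero constant times $\nabla F(x)$. So $I$ meets the linear space $\{h_1=\cdots=h_s=x\}$, which has codimension $sn$, only at the origin. Thus $\dim I\leq sn$, which settles \eqref{polar1} for $s=0$.

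For $s\geq1$ it follows that the tuples violating \eqref{polar1} form a constructible subset of $(\PP^{n-1})^s$ of codimension greater than $r/2$. The variety $(\PP^{\kappa-1})^s$ has dimension less than $r/4$. By Kleiman's theorem \cite{Kleiman}, its general translate under $\mathrm{GL}_n(\C)^s$ misses the closure of that subset. Rational points are Zariski dense in this group, so the translate can be taken to be rational. This proves \eqref{polar1}.

The assertion for $s=d-1$ is immediate. For \eqref{polar2}, choose $j$ with $m_j\neq0$. The cone in \eqref{polar1} is cut out of the cone in \eqref{polar2} by one homogeneous equation of positive degree, namely the vanishing of the $j$th coordinate of $G_s$.
\end{proof}

\subsection{Hilbert weights}
Let $Y\subset\PP^{N_0}$ be an irreducible complex variety of dimension $p\geq1$ and degree $\Delta$, with homogeneous coordinate ring $R=\bigoplus_uR_u$. If $J$ is a vector space of linear forms on $\PP^{N_0}$, the spaces $J^\mu R_{u-\mu}$ form a decreasing filtration of $R_u$. Put
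\[
\sigma_Y(u,J)=\frac{1}{u\dim R_u}\sum_{\mu=1}^u\dim(J^\mu R_{u-\mu}).
\]
Extend a basis of $J$ to a system of coordinates, and give weight $1$ to the coordinates in $J$ and weight $0$ to the others. Then $\sigma_Y(u,J)$ is the normalized $u$th Hilbert weight of $Y$, so the following result applies to it.

\begin{theorem}[Mumford {\cite[Proposition 2.11]{Mumford}}; Evertse--Ferretti {\cite[Theorem 4.1]{EF}}]\label{thmEF}
As $u\to\infty$, $\sigma_Y(u,J)$ tends to a limit $\sigma_Y(J)$, the normalized Chow weight. For every $u>\Delta$,
\[
\sigma_Y(u,J)\geq\sigma_Y(J)-(2p+1)\Delta/u .
\]
\end{theorem}

\section{A Roth-type theorem for polars}\label{secroth}

In this section and the next two, $\xi$ is a Schmidt point of rank $r>30$, and $Z$ is an $r$-dimensional irreducible component of $Z(\xi)$. For each $s$ we fix subspaces $V_1,\ldots,V_s$ as in Lemma \ref{lempolar}. A tuple $\hh$ is \emph{admissible} if each $h_i$ is a nonzero vector of $V_i\cap\Z^n$.

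\begin{theorem}\label{thmroth}
If $D$ is large enough in terms of $n$ and $d$, then for $0\leq s\leq d-2$, all admissible $\hh$, and all $m\in\Z^n\smallsetminus\{0\}$,
\begin{equation}\label{roth}
|m\wedge G_s(\xi;\hh)|\gtrsim|m|^{-6/r}\langle\hh\rangle^{-3}.
\end{equation}
In particular, $|G_s(\xi;\hh)|\gtrsim\langle\hh\rangle^{-3}$.
\end{theorem}

What matters is that the exponent of $|m|$ is $O(1/r)$ while that of $\langle\hh\rangle$ is an absolute constant. The proof uses the filtration method of \cite{FW,EF}; see also \cite{RV}. That method leaves exceptional subvarieties, so we need an estimate which is equally strong on every subvariety.

Fix $s\leq d-2$, and let
\[
B=\PP(V_1)\times\cdots\times\PP(V_s),\qquad\Pi=\PP^{n-1}\times B .
\]
Note that $\dim B\leq r/4$. We take coordinates on $V_i$ from a basis of $V_i\cap\Z^n$, and embed $\Pi$ in a projective space $\PP^{N_0}$ by the monomials in $(m,\hh)$ of multidegree $(1,3,\ldots,3)$. Both $N_0$ and $\deg\Pi$ are bounded in terms of $n$ and $d$.

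For $x\in\C^n$, the product of a coordinate of $m\wedge G_s(x;\hh)$ and a monomial of multidegree $(0,2,\ldots,2)$ is a linear form on $\PP^{N_0}$. We call these products \emph{generators}, and denote their span by $J_x$.

\begin{proposition}\label{propvolume}
For every irreducible subvariety $Y\subset\Pi$ of positive dimension, there is $x\in Z$ with $\sigma_Y(J_x)\geq1-4/r$.
\end{proposition}

We postpone the proof to Section \ref{secvolume}.

\begin{proof}[Proof of Theorem \ref{thmroth}]
For $y=(m,\hh)\in\Pi(\Q)$, represented by primitive integer vectors, let
\[
\mathcal H(y)=|m|\langle\hh\rangle^3,\qquad\eta(y)=\frac{|m\wedge G_s(\xi;\hh)|}{|m|\langle\hh\rangle}.
\]
We have $\eta(y)\neq0$. Otherwise the coordinates of $m\wedge G_s(\cdot\,;\hh)$, which are rational forms of degree less than $D$, would vanish on $Z$, contrary to \eqref{polar2}. It therefore suffices to prove that
\[
\mathcal S=\{y\in\Pi(\Q):\eta(y)\leq\mathcal H(y)^{-1-6/r}\}
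\]
is finite. Indeed, then $\eta\gtrsim\mathcal H^{-1-6/r}$ on $\Pi(\Q)$. Since $2+18/r\leq3$, this gives \eqref{roth} for primitive vectors, and hence for all vectors. Finiteness follows from the next claim with $Y=\Pi$.

\begin{claim}
Let $D$ be large enough in terms of $n,d,p,\Delta$. Then each irreducible subvariety $Y\subset\Pi$ over $\overline\Q$ of dimension at most $p$ and degree at most $\Delta$ contains only finitely many points of $\mathcal S$.
\end{claim}

We argue by induction on $p$, the case $p=0$ being trivial. Let $\dim Y=p\geq1$. If $Y$ is not defined over $\Q$, its rational points lie in its intersection with a distinct Galois conjugate. The components of that intersection have dimension less than $p$ and degree at most $\Delta^2$, so the inductive hypothesis applies.

Suppose then that $Y$ is defined over $\Q$, and let $u=(2p+1)\Delta n$. Since $r\leq n$, Proposition \ref{propvolume} and Theorem \ref{thmEF} give $x\in Z$ with $\sigma_Y(u,J_x)\geq1-5/r$. Fix a basis of $R_u$ consisting of monomials. Its cardinality $N$ is bounded in terms of $n,d,p,\Delta$, so we may require $D\geq udN$.

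We first pass from $x$ to $\xi$. The space $J_x^\mu R_{u-\mu}$ is spanned by the products of $\mu$ generators and $u-\mu$ coordinates. The coefficients of such a product in our basis are rational forms in $x$ of degree $\mu(d-1-s)\leq ud$. The minors of the resulting matrix are therefore rational forms of degree at most $D$. Since $x\in Z(\xi)$, a minor which is nonzero at $x$ is nonzero at $\xi$. Hence
\[
\sigma_Y(u,J_\xi)\geq1-5/r .
\]
Choose a basis $L_1,\ldots,L_N$ of $R_u$ adapted to the filtration $(J_\xi^\mu R_{u-\mu})_\mu$, in which $L_j$ is a product of $\mu_j$ generators and $u-\mu_j$ coordinates. Then $\sum_j\mu_j\geq(1-5/r)uN$. We view the $L_j$ as linear forms in the basis monomials. After multiplying each by a power of a nonzero coordinate of $\xi$, they are the rows of a matrix as in Definition \ref{defschmidt}, with $b=ud$.

For $y\in\mathcal S\cap Y$, let $\yy\in\Z^N\smallsetminus\{0\}$ be the vector of values of the basis monomials at $(m,\hh)$. It determines $y$, and $|\yy|\lesssim\mathcal H(y)^u$. Each generator is $O(\eta(y)\mathcal H(y))$ at $(m,\hh)$, so
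\[
\prod_{j=1}^N|L_j(\yy)|\lesssim\big(\eta(y)^{1-5/r}\mathcal H(y)\big)^{uN}\leq\mathcal H(y)^{-uN(r-30)/r^2}.
\]
Now $r>30$ and $\xi$ is a Schmidt point. So all but finitely many of these vectors $\yy$ lie in finitely many rational hyperplanes. Each hyperplane corresponds to a nonzero element of $R_u$, whose zero set in $Y$ has components of dimension $p-1$ and degree at most $u\Delta$. The inductive hypothesis completes the proof of the claim and of the theorem.
\end{proof}

\section{The volume computation}\label{secvolume}

\begin{proof}[Proof of Proposition \ref{propvolume}]
Let $p=\dim Y$, and let $\Sigma_x\subset\Pi$ be the set where $m\wedge G_s(x;\hh)=0$. By \eqref{polar2} and \eqref{polar1},
\begin{align*}
\dim\{(x,y)\in Z\times Y:y\in\Sigma_x\}&\leq p+r/2+1,\\
\dim\{(x,\hh)\in Z\times B:G_s(x;\hh)=0\}&\leq r/4+r/2<r .
\end{align*}
Therefore a general $x\in Z$ has the following two properties.
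\begin{itemize}
\item[(a)] The set $Y\cap\Sigma_x$ is empty or has dimension at most $p+1-r/2$.
\item[(b)] The multilinear map $\hh\mapsto G_s(x;\hh)$ defines a morphism $B\to\PP^{n-1}$, and $\Sigma_x$ is its graph.
\end{itemize}
Fix such an $x$ and write $J=J_x$. By (a), $J$ does not vanish identically on $Y$.

Let $Y'$ be the blow-up of $Y$ along the ideal generated by the coordinates of $m\wedge G_s(x;\hh)$, and let $\sE$ be the exceptional Cartier divisor. Equivalently, $Y'$ is the closure of the graph of the linear projection defined by $J$. Let $\sM$ and $\sA$ be the pullbacks to $Y'$ of $\mathcal O_{\PP^{n-1}}(1)$ and $\mathcal O_B(1,\ldots,1)$, and put
\[
\sL=\sM+3\sA,\qquad\sP=\sM+\sA-\sE,\qquad v(t)=(\sL-t\sE)^p .
\]
The class $\sP$ is globally generated by the coordinates of $m\wedge G_s$. Thus $\sP$ and $\sA$ are nef, and $v(1)=(\sP+2\sA)^p\geq0$. Also $v(0)=\deg Y$.

The ring $\bigoplus_{\mu,\mu'}J^\mu R_{\mu'}$ is the bihomogeneous coordinate ring of the graph $Y'$, whose two hyperplane classes are $\sL-\sE$ and $\sL$. Its Hilbert function agrees with its Hilbert polynomial once both degrees exceed a constant. So for all but a bounded number of the values $1\leq\mu\leq u$,
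\[
\dim(J^\mu R_{u-\mu})=\frac{u^p}{p!}\,v(\mu/u)+O(u^{p-1}).
\]
Since $\dim R_u\sim v(0)u^p/p!$, we obtain
\begin{equation}\label{integral}
\sigma_Y(J)=\frac1{v(0)}\int_0^1v(t)\,dt .
\end{equation}

By (b), the bundles $\sM$ and $\sA$ agree on each reduced component of $\sE$. So the class $\sL-t\sE=t\sP+(1-t)\sM+(3-t)\sA$ restricts there to $t\sP+(4-2t)\sA$, and
\begin{equation}\label{derivative}
-v'(t)=p\sum_{i+j=p-1}\binom{p-1}{i}\,(\sE\cdot\sP^i\cdot\sA^j)\,t^i(4-2t)^j .
\end{equation}
All these intersection numbers are nonnegative, and they vanish when $j$ exceeds the dimension of the image of $\sE$ in $B$. So in a nonzero term we have $j\leq r/4$. By (a) we also have $j\leq p+1-r/2$, that is, $i\geq r/2-2$. Consequently $i-j\geq r/4-2$.

Now $t^i(4-2t)^j=t^{i-j}\big(t(4-2t)\big)^j$, and $t(4-2t)$ increases on $[0,1]$. By \eqref{derivative}, $-v'(t)/t^{r/4-2}$ is nondecreasing on $(0,1]$. Hence
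\[
v(0)-v(t)=-t\int_0^1v'(t\theta)\,d\theta\leq t^{r/4-1}\big(v(0)-v(1)\big)\leq t^{r/4-1}v(0).
\]
Inserting this in \eqref{integral} gives $\sigma_Y(J)\geq1-4/r$.
\end{proof}

\section{The circle method in short boxes}\label{secbox}

We now prove Theorem \ref{thmbox}. We use van der Corput differencing, as in \cite{HB}, and treat the degrees in decreasing order, as in \cite{BHB}. Roth's theorem has been used on minor arcs before, in the Davenport--Heilbronn method for inequalities with algebraic coefficients; see for instance \cite{BCP}.

Let $T$ be large, let $T^{C_d/r}\leq K\leq cT$ with $c\leq1$, and put $U=T^{2^{d+2}d^2/r}$. With $\kappa$ as in Lemma \ref{lempolar}, we have
\begin{equation}\label{sizes}
U^\kappa\geq T^{d2^d},\qquad T^{6/r}\leq U,\qquad K\geq U^{4d^2}.
\end{equation}
The sum in Theorem \ref{thmbox} equals $\int_0^1S(\alpha)\ee(-\alpha\nu)\,d\alpha$, where
\[
S(\alpha)=\sum_{x\in\Z^n}w\Big(\frac{x-T\xi}{K}\Big)\ee\big(\alpha F(x)\big).
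\]
Call $\alpha$ \emph{significant} if $|S(\alpha)|\geq K^nT^{-d-1}$. Call a quantity \emph{negligible} if it is $O_A(T^{-A})$ for every $A$.

\subsection{Two lemmas on exponential sums}

\begin{lemma}\label{lemlinear}
Let $1\leq W\leq K'\leq T$. Let $g$ be a smooth function supported in a ball of radius $\asymp K'$, whose derivatives of each order $j\geq0$ are $O_j(K'^{-j})$. Let $\phi$ be a real polynomial of degree at most $d$ with $\nabla\phi=v+O(1/W)$ on that ball, where $v\in\R^n$. If $\|v\|>U/W$, then $\sum_{x\in\Z^n}g(x)\ee(\phi(x))$ is negligible.
\end{lemma}

\begin{proof}
Let $\psi(x)=\phi(x)-v\cdot x$. All norms on the space of polynomials of bounded degree are equivalent. So on the ball, the derivatives of $\psi$ of order $j\geq1$ are $O(W^{-1}K'^{1-j})=O(W^{-j})$. Hence the $j$th derivatives of $g\,\ee(\psi)$ are $O_j(W^{-j})$. Summing by parts $j$ times in a coordinate where $v$ is farthest from an integer bounds the sum by $O_j(T^nU^{-j})$.
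\end{proof}

\begin{lemma}\label{lemdiff}
Let $\alpha$ be significant, let $1\leq s\leq d-1$, and let $\ell\leq K/U$ be a positive integer. Then there is an admissible $\hh$ with $|h_i|\lesssim U$ such that
\[
\Big|\sum_{x\in\Z^n}g(x)\ee\big(\alpha F_{\ell\hh}(x)\big)\Big|\gtrsim K^nT^{-d2^d}.
\]
Here $F_{\ell\hh}$ is the iterated difference of $F$ with steps $\ell h_1,\ldots,\ell h_s$. The function $g$ is smooth, is supported where $|x-T\xi|\lesssim K$, and has $j$th derivatives $O_j(K^{-j})$.
\end{lemma}

\begin{proof}
Let $f$ be a bounded function supported in a ball of radius $O(K)$. Average $\sum_xf(x)$ over the shifts $\ell a$, where $a$ runs through $\lceil U\rceil^\kappa$ distinct vectors of $V_i\cap\Z^n$ of norm $O(U)$. The Cauchy--Schwarz inequality gives
\[
\Big|K^{-n}\sum_xf(x)\Big|^2\lesssim U^{-\kappa}+\max_{\substack{h\in V_i\cap\Z^n\\0<|h|\lesssim U}}\Big|K^{-n}\sum_xf(x+\ell h)\overline{f(x)}\Big| .
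\]
Apply this for $i=1,\ldots,s$, starting from the summand of $S(\alpha)$. At the $i$th step the left side is $\gtrsim T^{-(d+1)2^i}$. Since $(d+1)2^{d-1}<d2^d$, the term $U^{-\kappa}$ can be absorbed, by \eqref{sizes}. The resulting weight $g$ is a product of $2^s$ translates of the original one, including the original itself.
\end{proof}

We will use the identity
\begin{equation}\label{gradient}
\nabla F_{\ell\hh}(x)=\ell^s\int_{[0,1]^s}G_s\Big(x+\ell\sum_i\theta_ih_i;\,\hh\Big)\,d\theta .
\end{equation}

\subsection{The minor arcs}

\begin{proposition}\label{propminor}
Every significant $\alpha$ has the form $a/q+\beta$ with
\begin{equation}\label{major}
(a,q)=1,\qquad1\leq q\leq U^d,\qquad|\beta|\leq\frac{U^{2d^2}}{T^{d-1}K}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the rational approximation.}
Take $s=d-1$ in Lemma \ref{lemdiff}. By \eqref{gradient} and Lemma \ref{lempolar}, $F_{\ell\hh}$ has constant gradient $\ell^{d-1}G$, where $G$ is a nonzero integer vector of norm $O(U^{d-1})$ which may depend on $\ell$. Lemma \ref{lemlinear} with $W=K'=K$ gives
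\begin{equation}\label{top}
\|\alpha\ell^{d-1}G\|\leq U/K .
\end{equation}
With $\ell=1$, a nonzero coordinate of $G$ yields $\alpha=a/q+\beta$ with $(a,q)=1$, $q\leq U^d$ and $|\beta|\leq U/K$.

\emph{Step 2: lengthening the steps.}
We show by induction on $j\geq0$ that
\begin{equation}\label{top2}
|\beta|\ell^{d-1}\leq U/K\qquad\text{whenever }\ell=2^jq\leq K/U .
\end{equation}
The weaker bound $|\beta|\ell^{d-1}\leq U^{d^2}/K$ holds by Step 1 if $j=0$, and by the inductive hypothesis if $j>0$. So $|\beta\ell^{d-1}G|<1/2$, by \eqref{sizes}. Since $q\mid\ell$, inequality \eqref{top} now says that $|\beta\ell^{d-1}G|\leq U/K$. As $|G|\geq1$, this proves \eqref{top2}.

From now on $\ell$ is the largest of these numbers, so $q\mid\ell$ and $\ell\asymp K/U$.

\emph{Step 3: descent through the polars.}
Put $\lambda_s=\beta\ell^sT^{d-1-s}$ for $0\leq s\leq d-1$. Define $\gamma_{d-1}=1$ and $\gamma_s=\gamma_{s+1}+4s+3$, so that $\gamma_1=2d^2-3d-1$. We claim that
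\begin{equation}\label{descent}
|\lambda_s|\leq U^{\gamma_s}/K\qquad(1\leq s\leq d-1).
\end{equation}
For $s=d-1$ this is \eqref{top2}. Let $1\leq s\leq d-2$, assume \eqref{descent} for $s+1$, and take $\hh$ from Lemma \ref{lemdiff}. The values of $F_{\ell\hh}$ on $\Z^n$ are divisible by $q$, so $\alpha$ may be replaced by $\beta$ in the conclusion of that lemma.

Write $G=G_s(\xi;\hh)$. By \eqref{gradient}, for $|x-T\xi|\lesssim K$ we have
\[
|\beta\nabla F_{\ell\hh}(x)-\lambda_sG|\lesssim|\beta|\ell^sT^{d-2-s}KU^s=|\lambda_{s+1}|\frac{K}{\ell}U^s\lesssim\frac{U^{\gamma_{s+1}+s+1}}{K}.
\]
So Lemma \ref{lemlinear} provides $m\in\Z^n$ with
\begin{equation}\label{nearinteger}
|\lambda_sG-m|\leq U^{\gamma_{s+1}+s+2}/K .
\end{equation}
Since $|\lambda_s|=|\lambda_{s+1}|T/\ell\leq T/\ell$ and $|G|\lesssim U^s$, we have $|m|\lesssim T$. If $m\neq0$, then Theorem \ref{thmroth} and \eqref{nearinteger} give
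\[
T^{-6/r}U^{-3s}\lesssim|m\wedge G|\lesssim U^{\gamma_{s+1}+2s+2}/K .
\]
This implies $K\lesssim U^{\gamma_s+s}\leq U^{2d^2}$, contradicting \eqref{sizes}. So $m=0$. Theorem \ref{thmroth} also gives $|G|\gtrsim U^{-3s}$, and therefore $|\lambda_s|\lesssim U^{\gamma_s-1}/K$ by \eqref{nearinteger}. As $T$ is large, \eqref{descent} follows.

\emph{Step 4: the gradient.}
Split $S(\alpha)$ into residue classes $x=qz+b$. For some $b$, the sum
\[
\sum_{z\in\Z^n}w\Big(\frac{qz+b-T\xi}{K}\Big)\ee\big(\beta F(qz+b)\big)
\]
has modulus at least $(K/q)^nT^{-d-1}$. By \eqref{descent} with $s=1$, the gradient of its phase with respect to $z$ is
\[
q\lambda_0\nabla F(\xi)+O\big(q|\beta|T^{d-2}K\big)=q\lambda_0\nabla F(\xi)+O\big(qU^{\gamma_1+1}/K\big).
\]
Lemma \ref{lemlinear} with $K'=K/q$ provides $m\in\Z^n$ such that
\[
|q\lambda_0\nabla F(\xi)-m|\leq qU^{\gamma_1+2}/K .
\]
Here $|m|\lesssim1+qT/\ell\lesssim T$. If $m\neq0$, Theorem \ref{thmroth} with $s=0$ gives $K\lesssim T^{6/r}qU^{\gamma_1+2}\leq U^{2d^2}$, again a contradiction. So $m=0$ and $|\beta|T^{d-1}=|\lambda_0|\lesssim U^{\gamma_1+2}/K$, which proves \eqref{major}.
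\end{proof}

\subsection{The major arcs}

\begin{proof}[Proof of Theorem \ref{thmbox}]
By \eqref{sizes}, the arcs of $\R/\Z$ defined by \eqref{major} are disjoint. By Proposition \ref{propminor}, their complement contributes at most $K^nT^{-d-1}\leq K^{n-1}T^{-d}$.

Let $\alpha=a/q+\beta$ satisfy \eqref{major}, and put
\[
g_\beta(x)=w\Big(\frac{x-T\xi}{K}\Big)\ee\big(\beta F(x)\big),\qquad I(\beta)=\int_{\R^n}g_\beta(x)\,dx .
\]
The $j$th derivatives of $z\mapsto g_\beta(qz+b)$ are $O_j\big((qU^{2d^2}/K)^j\big)=O_j(U^{-j})$. Poisson summation in each residue class therefore shows that $S(\alpha)-q^{-n}S_{a,q}I(\beta)$ is negligible.

If $c$ is small enough, then $|\nabla F|\asymp T^{d-1}$ on the support of $g_\beta$, and integration by parts gives
\[
I(\beta)\lesssim K^n\big(1+|\beta|T^{d-1}K\big)^{-2}.
\]
By the coarea formula and Fourier inversion, $\int_\R I(\beta)\ee(-\beta\nu)\,d\beta=\mathfrak J(\nu)$. It follows that $\mathfrak J(\nu)\lesssim K^{n-1}T^{1-d}$, and that restricting $\beta$ as in \eqref{major} changes this integral by $O(K^{n-1}T^{1-d}/U)$.

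Finally, Birch's bound $S_{a,q}\lesssim_\epsilon q^{n-n/(2^{d-1}(d-1))+\epsilon}$ \cite[Lemma 5.4]{Birch} gives $q^{-n}S_{a,q}\lesssim q^{-3}$, because $n\geq r>C_d$. So $\mathfrak S(\nu)\lesssim1$, and the terms with $q>U^d$ contribute $O(1/U)$, uniformly in $\nu$. Altogether,
\[
\int_0^1S(\alpha)\ee(-\alpha\nu)\,d\alpha=\mathfrak S(\nu)\mathfrak J(\nu)+O\big(K^{n-1}T^{1-d}/U\big).\qedhere
\]
\end{proof}

\section{Counting rational points and bounding the exponent}\label{seccount}

\begin{proof}[Proof of Theorem \ref{thmcount}]
A rational point of $X$ is a nonsingular zero of $F$ over every $p$-adic field. So $X(\Q)\neq\emptyset$ implies $\mathfrak S(0)>0$ \cite[\S7]{Birch}.

Write $x^\perp=x-(x\cdot\xi)\xi$, and consider the cylinders
\[
\mathcal C(t,K)=\{x\in\R^n:t\leq x\cdot\xi<t+K,\ |x^\perp|\leq K\}.
\]
Let $t\to\infty$ and $K/t\to0$ with $K\geq t^{C_d/r}$. In the variable $(x-t\xi)/K$, the cone $F=0$ converges smoothly on bounded sets to the hyperplane $\nabla F(\xi)^\perp$. This hyperplane contains $\xi$. So it meets $\mathcal C(0,1)$ in a set of volume $v_k$, and meets the boundary of $\mathcal C(0,1)$ in a null set. Applying Theorem \ref{thmbox} to smooth majorants and minorants of the cylinder, we get
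\begin{equation}\label{cylinder}
\#\{x\in\Z^n\cap\mathcal C(t,K):F(x)=0\}=(c_\xi+o(1))K^{k+1}t^{1-d},\qquad c_\xi=\frac{v_k\mathfrak S(0)}{|\nabla F(\xi)|}.
\end{equation}

Let $M(t)$ be the number of integer zeros $x$ of $F$ with $x\cdot\xi>0$, $|x|\leq t$ and $\dist(x,\xi)\leq\rho$. We first show that
\begin{equation}\label{dominated}
M(t)\lesssim(t/T)^2\,T^{n-d}\rho^k\qquad(0<t\leq T).
\end{equation}
Put $\theta=C_d/(r-1)<1$ and $\rho_t=\max(\rho,t^{\theta-1})$. For large $t$, the zeros counted by $M(t)-M(t/2)$ are covered by $O(1/\rho_t)$ cylinders with $K\asymp t\rho_t$. By \eqref{cylinder}, their number is
\[
\lesssim t^{n-d}\rho_t^k=\max\big(t^{n-d}\rho^k,\ t^{\theta k-d+2}\big).
\]
This bound is trivial for bounded $t\geq1$, and $M(t)=0$ for $t<1$. Since $r-1\leq k$, we have $\theta k\geq C_d$, so both exponents of $t$ are at least $2$. Also $\rho_T=\rho$. Summing dyadically gives \eqref{dominated}.

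Next fix $0<\epsilon<\lambda\leq1$. The part of our region with $\epsilon T<|x|\leq\lambda T$ can be approximated from inside and from outside by stacks of disjoint cylinders $\mathcal C(t_j,K_j)$, where $K_j=(1\mp\epsilon)\rho t_j$ and $t_{j+1}=t_j+K_j$. Formula \eqref{cylinder} applies to all of them, since $K_j\gtrsim_\epsilon T^\theta$ and $\theta>C_d/r$. The main terms add up to Riemann sums for $c_\xi(1\mp\epsilon)^k\rho^k\int t^{n-d-1}\,dt$. Using \eqref{dominated} for the zeros with $|x|\leq\epsilon T$ and letting $\epsilon\to0$, we find
\[
M(\lambda T)=\Big(\frac{c_\xi\lambda^{n-d}}{n-d}+o(1)\Big)T^{n-d}\rho^k .
\]
By M\"obius inversion, $N_X(\xi;T,\rho)=\sum_{j\geq1}\mu(j)M(T/j)$. The theorem now follows from \eqref{dominated} and dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmexponent}]
By Lemma \ref{lemschmidt}, in both cases we may assume that $\xi$ is a Schmidt point, and that every rational form of degree at most $D$ vanishing at $\xi$ is divisible by $F$. In particular, $\xi$ is irrational and has rank $k+1$. Theorem \ref{thmcount} with $\rho=T^{-1+C_d/k}$ gives the first inequality of \eqref{mainineq}. The second follows from the definitions.

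For the third we follow \cite{MR}. Let $R$ be the homogeneous coordinate ring of $X$, and let $N=\dim R_u$, so that $N\sim du^k/k!$ as $u\to\infty$. The subspace $R_u^{(\mu)}$ of elements vanishing to order at least $\mu$ at $\xi$ has codimension at most $\binom{\mu+k-1}{k}$. Hence
\[
\frac1{uN}\sum_{\mu=1}^{du}\dim R_u^{(\mu)}\geq\frac1d\int_0^{d^{1/k}}(d-t^k)\,dt+o(1)=\frac{k}{k+1}d^{1/k}+o(1),
\]
where the error term depends only on $n$, $d$ and $u$. Let $\tau=(\mathrm e/d)^{1/k}$. Since $(1+1/k)^k<\mathrm e$, we can fix $u=u(n,d)$ for which the left side is at least some $\gamma>1/\tau$.

We may suppose that $\xi_1\neq0$. In the chart $x_1=1$, a form $P$ lies in $R_u^{(\mu)}$ if and only if $P-FQ$ vanishes to order $\mu$ at $\xi$ for some polynomial $Q$ of degree less than $\mu$. This is a linear system in the coefficients of $P$ and $Q$. Its entries are rational polynomials in the $\xi_i/\xi_1$, and its size and degrees are bounded in terms of $n$ and $d$. By Cramer's rule, after homogenizing with $\xi_1$ and enlarging $D$, the filtration $(R_u^{(\mu)})_{\mu\leq du}$ has an adapted basis $L_1,\ldots,L_N$ to which Definition \ref{defschmidt} applies. We also require $D\geq u$.

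Suppose that $x\in X(\Q)$ satisfies $\dist(x,\xi)\leq H(x)^{-\tau}$. Let $\yy\in\Z^N$ be the vector of values of a monomial basis of $R_u$ at a primitive representative of $x$. Then $|\yy|\lesssim H(x)^u$, and
\[
\prod_{j=1}^N|L_j(\yy)|\lesssim\big(H(x)\dist(x,\xi)^\gamma\big)^{uN}\leq H(x)^{-(\gamma\tau-1)uN}.
\]
So all but finitely many such $x$ lie on finitely many rational hypersurfaces of degree $u$ which do not contain $X$. None of these passes through $\xi$. Hence $\dist(x,\xi)$ is bounded below, and there are only finitely many such $x$. Thus $\omega_X(\xi)\leq\tau$.
\end{proof}

\end{document}
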